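\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sd}{\operatorname{Sd}}
\newcommand{\Out}{\operatorname{Out}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

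\title{\textbf{A Rationality Obstruction for Group von Neumann Algebras}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a dichotomy for factors generated by square integrable representations of arbitrary locally compact groups. Either an amplification of the factor contains a diffuse regular abelian subalgebra with expectation, or the group can be replaced by one with a compact open subgroup. In the second case the factor has an almost periodic weight with rational point spectrum. This yields factors that are not direct summands of any group von Neumann algebra, twisted or untwisted. We also determine exactly which free Araki--Woods factors are group von Neumann algebras. In particular, the one of type $\mathrm{III}_\lambda$ is the von Neumann algebra of a locally compact group if and only if $\lambda$ is rational.
\end{abstract}

\maketitle

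\section*{Introduction}

When a locally compact group $G$ has a compact open subgroup $K$, its modular function is a quotient of two indices:
\begin{align}\label{eqn:index}
    \Delta_G(s)=\frac{[K:K\cap sKs^{-1}]}{[K:K\cap s^{-1}Ks]}\in\Q_+ \qquad s\in G.
\end{align}
Such a group is \emph{almost unimodular} in the sense of Garcia Guinto and Nelson \cite{GGN25}, meaning that $\ker\Delta_G$ is open. They proved that almost unimodularity is equivalent to almost periodicity of the Plancherel weight on $L(G)$, whose point spectrum is then $\Delta_G(G)$ (see \cite{Miy25,GHN26} for later developments). Their theorem concerns one particular weight, and other weights can behave quite differently. For instance, $\R^\times\ltimes\R$ is not almost unimodular, and yet its von Neumann algebra is $B(\ell^2)$. In this article we show that almost periodicity and the rationality in (\ref{eqn:index}) nevertheless constrain the \emph{isomorphism class} of $L(G)$, with no assumption on $G$.

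The underlying question is which factors come from locally compact groups. We call a factor with separable predual \textbf{square integrable} if it is generated by a square integrable representation of some locally compact group $G$, or equivalently if it is isomorphic to a direct summand of $L(G)$. A twisted group von Neumann algebra is a direct summand of the von Neumann algebra of a central extension, so projective representations give nothing more.

This class is large. Group factors of type $\mathrm{III}_\lambda$ exist for every $\lambda$, both injective and non-injective \cite{Sut78,GGN25}, and further examples appear in \cite{Bla77,Rau19,BDV18}. In the other direction, $L(G)$ is always anti-isomorphic to itself, whereas some factors are not \cite{Con75}. This argument does not apply to direct summands, which the canonical anti-automorphism may permute. Donvil and Vaes \cite{DV25} found $\mathrm{II}_1$ factors that are not twisted von Neumann algebras of countable groups, even up to amplification. Their method uses a trace preserving comultiplication, which is not available for non-discrete groups. To our knowledge, no factor was previously known to lie outside the square integrable class.

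We call a factor $M$ \textbf{fibered} if $M\vt B(\ell^2)$ contains a diffuse regular abelian subalgebra with expectation. Diffuse factors with a Cartan subalgebra are fibered. Non-injective strongly solid factors of type $\mathrm{III}$ are not. Our main result says that, outside the fibered case, almost unimodular groups account for everything.

\begin{thmalpha}[{Theorem~\ref{thm:dichotomy}}]\label{introthm:A}
Let $M$ be a square integrable factor that is not fibered. Then $M$ is generated by a square integrable representation of a second countable group with a compact open subgroup. Consequently, $M$ admits an almost periodic weight whose point spectrum is contained in $\Q_+$.
\end{thmalpha}

\noindent This can be compared with Raum's theorem that C$^*$-simple groups are totally disconnected \cite[Theorem 6.1]{Rau19}. In our setting the group must be allowed to change, since multiplying it by $\R^\times\ltimes\R$ has no effect on a properly infinite $L(G)$. For full factors, Theorem~\ref{introthm:A} restricts the invariants introduced by Connes in \cite{Con74}.

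\begin{thmalpha}[{Theorem~\ref{thm:full}}]\label{introthm:B}
Let $M$ be a full square integrable factor that is not fibered. Then $M$ admits an almost periodic weight and $\Sd(M)\subset\Q_+$. If $M$ is of type $\mathrm{III}_\lambda$ with $0<\lambda<1$, then $\lambda$ is rational.
\end{thmalpha}

\noindent The hypothesis that $M$ is not fibered cannot be dropped (see Example~\ref{ex:sharp}). Every non-trivial subgroup of $\Q_+$ does occur as $\Sd(M)$. Indeed, for Shlyakhtenko's free Araki--Woods factors \cite{Shl97} the obstruction above is the only one.

\begin{thmalpha}[{Theorem~\ref{thm:FAW}}]\label{introthm:C}
Let $U$ be an orthogonal representation of $\R$ on a separable real Hilbert space $\H_\R$ of dimension at least two, and let $M=\Gamma(\H_\R,U)''$. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
    \item $M\cong L(G)$ for a totally disconnected locally compact group $G$;
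    \item $M\cong L(G)$ for a locally compact group $G$;
    \item $M$ is square integrable;
    \item the complexification of $U$ is a direct sum of characters $t\mapsto q^{it}$ with $q\in\Q_+$.
\end{enumerate}
\end{thmalpha}

\noindent Thus the free Araki--Woods factor of type $\mathrm{III}_\lambda$ is a group von Neumann algebra exactly when $\lambda\in\Q$. By contrast, it is the von Neumann algebra of a compact quantum group for every $\lambda$ \cite{DC09}. Our obstruction is modular in nature and gives no information about semifinite factors. We do not know whether all of these are square integrable.

To prove Theorem~\ref{introthm:A}, we remove the identity component of $G$ one type $\mathrm{I}$ normal subgroup $N$ at a time. A factorial summand of $L(G)$ determines an ergodic measure class on $\widehat N$. If it is carried by an orbit, then Mackey's normal subgroup analysis \cite{Mac58} replaces $G$ by a group of smaller dimension. If not, we show that the summand is fibered. The center of $L(N)$ is regular, but in general it is not the range of a normal conditional expectation. We therefore pass to the functions that factor through a cross section of the action, following an idea of Feldman, Hahn, and Moore \cite{FHM78}. This is done in Sections~\ref{sec:normal} and \ref{sec:dichotomy}.

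In Section~\ref{sec:FAW} we prove Theorem~\ref{introthm:C}. The necessity of (iv) combines Theorem~\ref{introthm:A} with the strong solidity theorem of Boutonnet, Houdayer, and Vaes \cite{BHV18}. For sufficiency we use HNN extensions over $\widehat\Z$, which resemble the completed Baumslag--Solitar groups of \cite{Rau19}. We identify their von Neumann algebras using Ueda's $2\times2$ matrix description of HNN extensions \cite{Ued05} and matrix computations in the spirit of \cite{Shl97,Shl99,HN20}.

\section{Preliminaries}

Subalgebras of von Neumann algebras are unital and weakly closed. A subalgebra $A\leq M$ is \emph{with expectation} if it is the range of a faithful normal conditional expectation, and it is \emph{regular} if the unitaries $u\in M$ with $uAu^*=A$ generate $M$. Being fibered depends only on $M\vt B(\ell^2)$. We call a faithful normal semifinite weight \emph{rational} if its modular operator is diagonalizable with eigenvalues in $\Q_+$.

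We write $\lambda_G$ and $\rho_G$ for the left and right regular representations of $G$, and $G^\circ$ for its identity component. The algebra $L(G)$ is in standard form on $L^2(G)$, and the modular conjugation $J$ satisfies $J\lambda_G(s)J=\rho_G(s)$. A factor representation is square integrable if and only if it is quasi-equivalent to a subrepresentation of $\lambda_G$ \cite[Proposition 2.3]{Ros78}. So the square integrable factors are the algebras $L(G)z$ with separable predual, where $z$ is a minimal central projection.

\begin{lem}\label{lem:countable}
Every square integrable factor is a direct summand of $L(G)$ for a second countable group $G$.
\end{lem}
\begin{proof}
Write the factor as $L(G)z$. Its standard Hilbert space $zL^2(G)$ is separable, and so lies in $L^2(G_0)$ for a $\sigma$-compact open subgroup $G_0$. Translation invariance forces $G_0=G$. Separability also shows that the kernel of $\lambda_G(\cdot)z$ is a countable intersection of neighborhoods of $e$. By the Kakutani--Kodaira theorem \cite[Theorem 8.7]{HR79}, this kernel contains a compact normal subgroup $C$ with $G/C$ second countable. Then $z$ lies under the central projection $p$ onto the $C$-invariant vectors, and $L(G)p\cong L(G/C)$.
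\end{proof}

From now on all locally compact groups are second countable and all Hilbert spaces are separable.

\begin{lem}\label{lem:rational}
If $G$ has a compact open subgroup, then every direct summand $L(G)z$ admits a rational weight.
\end{lem}
\begin{proof}
The modular operator of the Plancherel weight is multiplication by $\Delta_G$, which is diagonalizable with rational eigenvalues by (\ref{eqn:index}) (see \cite[Theorem A and Examples 2.4]{GGN25}). It commutes with $z$, and its restriction to $zL^2(G)$ is the modular operator of the restricted weight.
\end{proof}

Let $N$ be a closed normal subgroup of $G$ that is of type $\mathrm{I}$. We recall some standard facts from \cite[Chapter 8]{Dix77} and \cite[Section 7]{Mac58}. The dual $\widehat N$ is a standard Borel space. It carries the Borel action $g\cdot\pi=\pi(g^{-1}\,\cdot\,g)$ of $G$, under which $N$ acts trivially. Orbits are Borel, stabilizers are closed, and the orbit equivalence relation is Borel. The central decomposition of $\lambda_N$ gives a projection valued measure $P_N$ on $\widehat N$ that generates the center of $L(N)$. For a bounded Borel function $f$ on $\widehat N$, we put $P_N(f):=\int f\,dP_N$ and denote by $P(f)$ its image under the embedding $L(N)\leq L(G)$. We identify sets with their indicator functions. Writing $f^g(x):=f(gx)$, one has
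\begin{align}\label{eqn:covariance}
    \lambda_G(g)^*P(f)\lambda_G(g)=P(f^g)\qquad g\in G.
\end{align}
In particular, $P(\cO)$ is central in $L(G)$ for every orbit $\cO$.

Fix a Borel section $\sigma\colon G/N\to G$. Identify $L^2(G)$ with $L^2(G/N,L^2(N))$ by sending $\xi$ to the function $y\mapsto\xi(\sigma(y)\,\cdot\,)$. For $n\in N$, the operator $\lambda_G(n)$ acts on the fiber over $y$ by $\lambda_N(\sigma(y)^{-1}n\sigma(y))$. Since $\Delta_G|_N=\Delta_N$, the operator $\rho_G(n)$ acts on each fiber by $\rho_N(n)$. The left and right actions of a central element of $L(N)$ on $L^2(N)$ agree, and so
\begin{align}\label{eqn:fibers}
    [P(f)\xi](y)=P_N(f^{\sigma(y)})\xi(y)\qquad\text{ and }\qquad [JP(f)^*J\xi](y)=P_N(f)\xi(y).
\end{align}

\section{Type I Normal Subgroups}\label{sec:normal}

Throughout this section, $N$ is a closed normal type $\mathrm{I}$ subgroup of $G$. If $z\in L(G)$ is a minimal central projection, then either $z\leq P(\cO)$ for some orbit $\cO\subset\widehat N$, or $zP(\cO)=0$ for all orbits. We treat these cases in turn.

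\subsection{The transitive case}

The following is a form of Mackey's analysis \cite[Section 8]{Mac58}. We include a proof because we need to keep track of the regular representation.

\begin{prop}\label{prop:transitive}
Let $\pi\in\widehat N$ have orbit $\cO$ and stabilizer $G_\pi$, and suppose $P(\cO)\neq0$. Then there exist a locally compact group $H$ with a central subgroup $T\cong\T$ satisfying $H/T\cong G_\pi/N$, a central projection $z'\in L(H)$, and a Hilbert space $\K$ such that
\[
    L(G)P(\cO)\cong B(\K)\vt L(H)z'.
\]
\end{prop}
\begin{proof}
By (\ref{eqn:fibers}), the representation $\lambda_G(\cdot)P(\cO)$ is induced from $\lambda_N(\cdot)P_N(\cO)$. The latter is quasi-equivalent to a direct integral of representations in $\cO$, and each of these induces a representation equivalent to $\Ind_N^G\pi$. Induction commutes with direct sums and direct integrals \cite[Theorem 10.1]{Mac52}, and a direct integral of representations equivalent to a fixed one is a multiple of it \cite[8.1.7]{Dix77}. Hence
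\[
    L(G)P(\cO)\cong(\Ind_N^G\pi)(G)''.
\]

Put $\Pi:=\Ind_N^{G_\pi}\pi$, so that $\Ind_N^G\pi\cong\Ind_{G_\pi}^G\Pi$ acts on $L^2(G/G_\pi)\otimes\H_\Pi$. Its restriction to $N$ is a direct integral over $G/G_\pi$ of multiples of the pairwise inequivalent representations $g\cdot\pi$. As $N$ is of type $\mathrm{I}$, this is the central decomposition, so the image of $N$ generates an algebra containing $L^\infty(G/G_\pi)\otimes\C$. Thus the commutant of the induced representation equals the commutant of its canonical system of imprimitivity, which is $\C\otimes\Pi(G_\pi)'$ (see \cite[Chapter 6]{Fol16}). Therefore
\[
    (\Ind_N^G\pi)(G)''\cong B(L^2(G/G_\pi))\vt\Pi(G_\pi)''.
\]

Now consider the Polish group
\[
    \widetilde G:=\{(g,u)\in G_\pi\times U(\H_\pi)\colon u\pi(n)u^*=\pi(gng^{-1})\ \forall n\in N\}.
\]
The first projection maps $\widetilde G$ onto $G_\pi$ with kernel $\T$. It is open by the open mapping theorem, so $\widetilde G$ is locally compact. The graph $\widetilde N$ of $\pi$ is a closed normal subgroup. Let $H:=\widetilde G/\widetilde N$ and let $T$ be the image of $\T$. Then $T\cong\T$ is central and $H/T\cong G_\pi/N$.

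Let $\widetilde\pi(g,u):=u$, and define a character of $\widetilde N\T$ by $\chi(n,\zeta\pi(n)):=\overline\zeta$. The pullback of $\pi$ to $\widetilde N\T$ is $\widetilde\pi\otimes\chi$. Hence the pullback of $\Pi$ to $\widetilde G$ is
\[
    \Ind_{\widetilde N\T}^{\widetilde G}\left(\widetilde\pi|_{\widetilde N\T}\otimes\chi\right)\cong\widetilde\pi\otimes\Ind_T^H\chi.
\]
Here $\Ind_T^H\chi\cong\lambda_H(\cdot)z'$, where $z'$ is the central projection on which $T$ acts by $\chi$. The image of $\widetilde N$ generates $B(\H_\pi)\otimes\C$, and so $\Pi(G_\pi)''\cong B(\H_\pi)\vt L(H)z'$. Take $\K:=L^2(G/G_\pi)\otimes\H_\pi$.
\end{proof}

\subsection{The properly ergodic case}

We will use Kechris' theorem on lacunary sections \cite{Kec92}. For any Borel action of $G$ on a standard Borel space, it provides a Borel set $Y$ meeting every orbit and a neighborhood $W$ of $e$ such that $Wy\cap Y=\{y\}$ for all $y\in Y$.

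\begin{prop}\label{prop:ergodic}
Let $z\in L(G)$ be a minimal central projection such that $zP(\cO)=0$ for every orbit $\cO\subset\widehat N$. Then $M:=L(G)z$ is fibered.
\end{prop}
\begin{proof}
\textbf{Step 1: a diffuse abelian subalgebra.} Choose $Y\subset\widehat N$ and $W$ as above, and a compact symmetric neighborhood $V$ of $e$ with $V^4\subset W$. Then $r(vy):=y$, for $v\in V^2$ and $y\in Y$, is a well-defined map $V^2Y\to Y$. For Borel $Y_0\subset Y$ and $k=1,2$, the set $V^kY_0$ is the projection of $\{(x,v)\in\widehat N\times V^k\colon v^{-1}x\in Y_0\}$. Each non-empty section of this Borel set is the intersection of $V^k$ with a coset of a stabilizer, and so is compact. Hence $V^kY_0$ is Borel \cite[Theorem 18.18]{Kec95}, and $r$ is a Borel map.

Let $(g_n)_{n\geq0}$ be dense in $G$ with $g_0=e$. Then $\widehat N=\bigcup_ng_n^{-1}VY$, so (\ref{eqn:covariance}) gives
\begin{align}\label{eqn:nonnull}
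    zP(VY)\neq0.
\end{align}
Extend $r$ to a Borel map $\widehat N\to Y$ by $r(x):=r(g_nx)$, where $n$ is least with $g_nx\in V^2Y$. Note that $r(x)\in Gx$ for all $x$. For bounded Borel functions $f$ on $Y$ put $a(f):=P(f\circ r)$, and let $A\leq M$ be the abelian von Neumann algebra consisting of the elements $a(f)z$. Each fiber of $r$ lies in an orbit, so $A$ is diffuse.\\

\noindent\textbf{Step 2: partial isometries normalizing $A$.} Each set $Vg_nx$ contains at most one point of $Y$, and these sets cover $Gx$. So the orbit equivalence relation restricts to a countable Borel equivalence relation on $Y$. By \cite[Theorem 1]{FM77}, it is the union of the graphs of countably many Borel automorphisms $\phi_n$ of $Y$. Given $g\in G$, we can therefore partition $\widehat N$ into Borel sets $F_n$ such that $r(gx)=\phi_n(r(x))$ for $x\in F_n$. By (\ref{eqn:covariance}), the partial isometries $v_n:=\lambda_G(g)P(F_n)z$ satisfy
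\begin{align}\label{eqn:normalizing}
    a(f)v_n=v_na(f\circ\phi_n)\qquad\text{ and }\qquad\sum_nv_n=\lambda_G(g)z.
\end{align}
Their initial and final projections commute with $A$. Let $\mathcal V$ be the set of all partial isometries obtained in this way as $g$ varies.\\

\noindent\textbf{Step 3: an expectation.} Call $\omega\in M_*^+$ \emph{$A$-central} if $\omega(ax)=\omega(xa)$ for all $a\in A$ and $x\in M$. We first find a non-zero example. By (\ref{eqn:nonnull}), $zJP(VY)J$ is a non-zero element of $L(G)'$. The left translates of $L^2(VN)$ span a dense subspace of $L^2(G)$, so there is $\eta\in L^2(VN)$ such that $\xi:=JP(VY)J\eta$ satisfies $z\xi\neq0$. By (\ref{eqn:fibers}), $\xi(y)$ lies in the range of $P_N(VY)$ and vanishes unless $\sigma(y)\in VN$. For such $y$ and all $x\in VY$ we have $r(\sigma(y)x)=r(x)$. Using (\ref{eqn:fibers}) again gives
\[
    a(f)\xi=Ja(f)^*J\xi
\]
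for all $f$. The same identity holds for $z\xi$, so its vector functional is $A$-central.

Let $p_0\neq0$ be the supremum of the supports of all $A$-central functionals. If $\omega$ is $A$-central and $v\in\mathcal V$, then $\omega(v^*\,\cdot\,v)$ is $A$-central by (\ref{eqn:normalizing}), and so it vanishes on $z-p_0$. It follows that $(z-p_0)vp_0=0$. Summing as in (\ref{eqn:normalizing}) gives $(z-p_0)\lambda_G(g)p_0=0$ for all $g\in G$. Hence $p_0$ is central, and $p_0=z$. A countable sum of $A$-central functionals thus gives a faithful normal state $\varphi$ with $A\leq M^\varphi$.

Let $C:=A'\cap M$ and let $Z$ be the center of $C$. Then $Z$ is diffuse because it contains $A$. It is globally invariant under $\sigma^\varphi$, and so it is with expectation in $M$ by Takesaki's theorem \cite[Theorem IX.4.2]{Tak03}. Hence $Z\otimes\C$ is with expectation in $M\vt B(\ell^2)$.\\

\noindent\textbf{Step 4: regularity.} Identify $Z$ with $Z\otimes\C$, and let $\cP\leq M\vt B(\ell^2)$ be generated by its normalizer. Then $\cP$ contains the relative commutant of $Z$, and in particular $C\vt B(\ell^2)$. By (\ref{eqn:normalizing}), it suffices to show that $v\otimes1\in\cP$ for every $v\in\mathcal V$.

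Put $p:=v^*v$ and $q:=vv^*$, which lie in $C$. We have $vAv^*=Aq$. Taking relative commutants and then centers gives $vCv^*=qCq$ and $vZv^*=Zq$. Let $\bar p,\bar q\in Z$ be the central supports of $p,q$ in $C$. Properly infinite projections in $C\vt B(\ell^2)$ with the same central support are equivalent. So there are partial isometries $w_p,w_q\in C\vt B(\ell^2)$ from $p\otimes1$ to $\bar p$ and from $q\otimes1$ to $\bar q$. Then
\[
    w:=w_q(v\otimes1)w_p^*
\]
has initial projection $\bar p$ and final projection $\bar q$, and conjugation by $w$ is an isomorphism $\beta\colon Z\bar p\to Z\bar q$.

Choose a maximal orthogonal family of non-zero projections $e_k\in Z\bar p$ with $\beta(e_k)e_k=0$, and put $e_\infty:=\bar p-\sum_ke_k$. If $f\leq e_\infty$ is a projection in $Z$, then $f(1-\beta(f))$ and $\beta^{-1}(\beta(f)(1-f))$ are subprojections of $f$ that are orthogonal to their images under $\beta$. Both vanish by maximality, so $\beta(f)=f$. Hence $we_\infty$ commutes with $Z$ and lies in $\cP$. For each $k$, the unitary
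\[
    u_k:=we_k+e_kw^*+1-e_k-\beta(e_k)
\]
normalizes $Z$, so $we_k=u_ke_k\in\cP$. Therefore $w\in\cP$, and $v\otimes1=w_q^*ww_p\in\cP$.
\end{proof}

\section{The Dichotomy}\label{sec:dichotomy}

Proposition~\ref{prop:transitive} divides out $N$ but adds a circle. To lower the dimension we therefore need normal subgroups of dimension at least two.

\begin{lem}\label{lem:Lie}
Suppose $G^\circ$ is a Lie group and $T\cong\T$ is a central subgroup of $G$ with $T\neq G^\circ$. Then $G$ has a closed connected normal subgroup $N$ of type $\mathrm{I}$ with $\dim N\geq2$.
\end{lem}
\begin{proof}
If $G^\circ/T$ is semisimple, take $N:=G^\circ$. Its universal cover is the product of $\R$ and a connected semisimple Lie group, so $N$ is of type $\mathrm{I}$ by \cite{HC53}.

Otherwise, consider the closure of the last non-trivial term in the derived series of the solvable radical of $G^\circ/T$. This is a non-trivial connected abelian subgroup that is invariant under all topological automorphisms of $G^\circ/T$. Its preimage $N$ is therefore closed, connected, and normal in $G$, and $\dim N\geq2$. Since $[N,N]\subset T$, the Lie group $N$ is nilpotent, and hence of type $\mathrm{I}$ by \cite{Dix59}.
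\end{proof}

\begin{thm}[{Theorem~\ref{introthm:A}}]\label{thm:dichotomy}
Let $M$ be a square integrable factor that is not fibered. Then $M$ is a direct summand of the von Neumann algebra of a second countable group with a compact open subgroup. In particular, $M$ admits a rational weight.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:countable}, $M\cong L(G)z$ with $G$ second countable. Suppose $N\leq G^\circ$ is a closed normal type $\mathrm{I}$ subgroup of $G$ such that $G^\circ/N$ is a Lie group. Proposition~\ref{prop:ergodic} shows that $z\leq P(\cO)$ for the orbit $\cO$ of some $\pi\in\widehat N$. Proposition~\ref{prop:transitive} then gives
\begin{align}\label{eqn:reduction}
    M\cong B(\K)\vt L(H)z''
\end{align}
for a minimal central projection $z''\in L(H)$, where $H$ has a central subgroup $T\cong\T$ with $H/T\cong G_\pi/N$. The factor $L(H)z''$ is again not fibered. The identity component of $G_\pi/N$ is a closed subgroup of $(G/N)^\circ=G^\circ/N$. An extension of a Lie group by a Lie group is a Lie group \cite{Iwa49}, so $H^\circ$ is a Lie group and
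\begin{align}\label{eqn:dimension}
    \dim H^\circ\leq\dim(G^\circ/N)+1.
\end{align}

We first apply this reduction with $N$ the largest compact normal subgroup of $G^\circ$. This subgroup exists and $G^\circ/N$ is a Lie group \cite{Iwa49,Yam53}. It is normal in $G$ by uniqueness, and it is of type $\mathrm{I}$ by compactness. We obtain (\ref{eqn:reduction}) with $H^\circ$ a Lie group.

As long as $H^\circ\neq T$, we apply the reduction again to $L(H)z''$, using the subgroup from Lemma~\ref{lem:Lie}. By (\ref{eqn:dimension}), each step strictly lowers the dimension of the identity component. After finitely many steps we reach (\ref{eqn:reduction}) with $H^\circ=T$. Then $H/T$ is totally disconnected, so it has a compact open subgroup by van Dantzig's theorem. Its preimage is a compact open subgroup of $H$.

Finally, $B(\K)$ is a direct summand of $L(F)$ for a group $F$ with a compact open subgroup. Take $F=\mathrm{SU}(2)$ if $\dim\K<\infty$, and $F=\Q_p^\times\ltimes\Q_p$ otherwise (see \cite[Examples 5.3]{GGN25}). Thus $M$ is a direct summand of $L(F\times H)$, and Lemma~\ref{lem:rational} applies.
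\end{proof}

For a factor $M$, let $\delta_M\colon\R\to\Out(M)$ send $t$ to the class of $\sigma_t^\psi$, which is independent of the weight $\psi$. When $M$ is full, $\Out(M)$ is a Polish group. Connes' invariant $\tau(M)$ is then the weakest topology on $\R$ making $\delta_M$ continuous. If $M$ has almost periodic weights, $\Sd(M)$ is the intersection of their point spectra \cite{Con74}.

\begin{lem}\label{lem:tau}
Let $M$ be a full factor with a rational weight. Let $U$ be a unitary representation of $\R$ such that $U_{t_n}\to1$ strongly whenever $\delta_M(t_n)\to1$. Then $U$ is a direct sum of characters $t\mapsto q^{it}$ with $q\in\Q_+$.
\end{lem}
\begin{proof}
Let $\Sigma$ be the compact metrizable dual of the discrete group $\Q_+$. The homomorphism $\iota\colon\R\to\Sigma$ given by $\iota(t)(q)=q^{it}$ is injective and has dense range. Let $\psi$ be a rational weight. If $\iota(t_n)\to1$, then $\Delta_\psi^{it_n}\to1$ strongly. So $\delta_M(t_n)\to1$, and hence $U_{t_n}\to1$. Thus $U\circ\iota^{-1}$ is strongly continuous on the dense subgroup $\iota(\R)$. It extends to a representation of $\Sigma$, which is a direct sum of characters.
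\end{proof}

\begin{thm}[{Theorem~\ref{introthm:B}}]\label{thm:full}
Let $M$ be a full square integrable factor that is not fibered. Then $M$ admits an almost periodic weight and $\Sd(M)\subset\Q_+$. If $M$ is of type $\mathrm{III}_\lambda$ with $0<\lambda<1$, then $\lambda\in\Q$.
\end{thm}
\begin{proof}
The first claim follows from Theorem~\ref{thm:dichotomy} and the definition of $\Sd(M)$. If $M$ is of type $\mathrm{III}_\lambda$, then $\delta_M$ has kernel $\frac{2\pi}{\log\lambda}\Z$. It therefore induces a continuous injection of a circle into the Hausdorff group $\Out(M)$, which is a homeomorphism onto its image. So Lemma~\ref{lem:tau} applies to $U_t=\lambda^{it}$.
\end{proof}

\begin{ex}\label{ex:sharp}
For every $0<\lambda<1$ there is a full group factor of type $\mathrm{III}_\lambda$. By \cite{BG03}, we can choose $a,b\in\mathrm{SL}_2(\Q)$ that freely generate a dense subgroup of $\mathrm{SL}_2(\R)$. The group $\Lambda\leq\mathrm{GL}_2(\R)$ generated by $a$ and $\lambda^{1/2}b$ is free, and it acts essentially freely on $\R^2$. Its subgroup $\Lambda_1:=\Lambda\cap\mathrm{SL}_2(\R)$ is an infinite normal subgroup of $\langle a,b\rangle$, and so is dense in $\mathrm{SL}_2(\R)$. Since $\Lambda_1$ has rational entries, its translation action on $\mathrm{SL}_2(\R)$ is strongly ergodic \cite{BIS17}. Hence so are the actions of $\Lambda_1$ and $\Lambda$ on $\R^2$. Strongly ergodic free actions of free groups give full factors \cite{HI16}, so
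\[
    L(\Lambda\ltimes\widehat{\R^2})\cong L^\infty(\R^2)\rtimes\Lambda
\]
is full. It is of type $\mathrm{III}_\lambda$ because $\Lambda_1$ is ergodic and $\det(\Lambda)=\lambda^\Z$. For irrational $\lambda$, the proof of Theorem~\ref{thm:full} shows that this factor has no rational weight. It has a Cartan subalgebra, in agreement with Theorem~\ref{thm:dichotomy}.$\hfill\blacksquare$
\end{ex}

\section{Free Araki--Woods Factors}\label{sec:FAW}

Let $U$ be an orthogonal representation of $\R$ on a separable real Hilbert space $\H_\R$ with $\dim\H_\R\geq2$, and let $M=\Gamma(\H_\R,U)''$. If $U$ is trivial, then $M$ is a free group factor. For non-trivial $U$ we use the following facts.
\begin{enumerate}[label=(F\arabic*)]
    \item\label{F:tau} $M$ is a full factor of type $\mathrm{III}$, and in particular is non-injective. The topology $\tau(M)$ is the weakest one making $U$ strongly continuous (see \cite{Shl99} and \cite[Th\'eor\`eme 2.7]{Vae05}).
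    \item\label{F:solid} $M$ is strongly solid: the normalizer of any diffuse injective subalgebra with expectation generates an injective algebra \cite{BHV18}.
    \item\label{F:class} If the complexification of $U$ is a direct sum of characters $t\mapsto q^{it}$, then the isomorphism class of $M$ depends only on the subgroup $\Lambda\leq\R_+$ generated by these $q$ \cite{Shl97}. We denote it by $T_\Lambda$.
    \item\label{F:circular} Direct sums of representations correspond to free products with respect to the free quasi-free states. The trivial one-dimensional representation gives a diffuse abelian algebra. For $0<q<1$, the rotation of $\R^2$ with eigenvalues $q^{\pm it}$ gives the algebra generated by $\ell(\xi)+q^{1/2}\ell(\eta)^*$ with its vacuum state, where $\xi,\eta$ are orthonormal and $\ell$ denotes creation operators on the full Fock space \cite{Shl97}.
\end{enumerate}

\subsection{Operator valued semicircular families}

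Let $\E\colon\cM\to\cN$ be a faithful normal conditional expectation. A family $(y_i)$ in $\cM$ that is closed under adjoints is \emph{semicircular over $\cN$} if its $\cN$-valued free cumulants of order different from two vanish. Equivalently, every moment $\E(x_0y_{i_1}x_1\cdots y_{i_k}x_k)$ with $x_j\in\cN$ is the sum, over non-crossing pairings, of the corresponding nested compositions of the \emph{covariances} $x\mapsto\E(y_ixy_j)$ \cite{Spe98}. We need three properties.
\begin{enumerate}[label=(S\arabic*)]
    \item\label{S:union} A union of semicircular families that are free over $\cN$ is semicircular over $\cN$, and covariances between different families vanish \cite{Spe98}.
    \item\label{S:free} Let $\mathcal F\colon\cN\to\cD$ be a faithful normal conditional expectation. A family is semicircular over $\cD$ with covariances $\eta_{ij}\colon\cD\to\cD$ and free from $\cN$ over $\cD$ if and only if it is semicircular over $\cN$ with covariances $\eta_{ij}\circ\mathcal F$ \cite[Section 3]{NSS02}.
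    \item\label{S:entries} If $(e_{kl})$ are matrix units in $\cN$ and $(y_i)$ is semicircular over $\cN$, then the entries $e_{0k}y_ie_{l0}$ are semicircular over $e_{00}\cN e_{00}$. This is immediate from the moment formula.
\end{enumerate}
For an open subgroup $H\leq G$, we write $\E_H\colon L(G)\to L(H)$ for the faithful normal conditional expectation given by $\E_H(\lambda_G(g))=1_H(g)\lambda_G(g)$.

\subsection{The groups}

Let $K:=\widehat\Z$ be the profinite completion of $\Z$, and let $I\cong\Q/\Z$ be its dual group. Both are written additively. Put $\Omega:=\bigsqcup_{n\geq1}K/nK$ and
\[
    S:=\Big(\bigoplus_\Omega\Z/2\Z\Big)\rtimes K,
\]
where the direct sum is discrete. Then $K$ is a compact open subgroup of $S$.

\begin{lem}\label{lem:base}
There are a diffuse abelian von Neumann algebra $Q$ with a faithful normal state $\omega$ and an isomorphism $L(S)\cong Q\vt B(\ell^2(I))$ such that
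\[
    \lambda_S(k)=\sum_{i\in I}i(k)\,1\otimes e_{ii}\qquad\text{ and }\qquad\E_K(x\otimes e_{ij})=\delta_{ij}\,\omega(x)\,1\otimes e_{ii}
\]
for $k\in K$, $x\in Q$, and $i,j\in I$.
\end{lem}
\begin{proof}
We have $L(S)\cong L^\infty(X)\rtimes K$ for $X:=\{\pm1\}^\Omega$ with its Haar measure. A non-trivial translation of $K/nK$ has at most $n/2$ orbits. So a point of $\{\pm1\}^{K/nK}$ is fixed by some such translation with probability at most $n2^{-n/2}$. By the Borel--Cantelli lemma, the stabilizer of almost every point of $X$ lies in $nK$ for all large $n$, and is therefore trivial. Every orbit is null, having measure at most $n2^{-n}$ for all $n$. Since $K$ is compact, it follows that $X\cong X_0\times K$ as a probability $K$-space, where $X_0$ is non-atomic with the trivial action. Thus $L(S)\cong L^\infty(X_0)\vt B(L^2(K))$. Let $\omega$ be integration on $Q:=L^\infty(X_0)$. As $\E_K(f\lambda_S(k))=(\int_Xf)\lambda_S(k)$ for $f\in L^\infty(X)$, both formulas follow on using the characters of $K$, suitably labeled, as a basis of $L^2(K)$.
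\end{proof}

Fix a non-trivial subgroup $\Lambda\leq\Q_+$. For each $q\in\Lambda\cap(0,1)$, write $q=m_q/n_q$ with $m_q,n_q$ positive integers. Since $K$ is torsion-free, $\theta_q(m_qk):=n_qk$ defines an isomorphism $\theta_q\colon m_qK\to n_qK$ between open subgroups of indices $m_q$ and $n_q$. Define the multiple HNN extension
\[
    G_\Lambda:=\left\langle S,\ s_q,\ t_q\ \middle|\ s_qks_q^{-1}=t_qkt_q^{-1}=\theta_q(k)\ \text{ for }q\in\Lambda\cap(0,1),\ k\in m_qK\right\rangle.
\]
Conjugation by each stable letter is a homeomorphism between open subgroups of $K$. So $G_\Lambda$ has a unique group topology for which $S$ is an open subgroup with its given topology. It is second countable, totally disconnected, and locally compact.

\begin{thm}\label{thm:realization}
For every non-trivial subgroup $\Lambda\leq\Q_+$, one has $L(G_\Lambda)\cong T_\Lambda$.
\end{thm}
\begin{proof}
Write $G:=G_\Lambda$ and $\E:=\E_S$. In the first three steps we fix $q$ and omit it from the notation. We also write $\theta$ for the induced isomorphism $L(mK)\to L(nK)$.\\

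\noindent\textbf{Step 1: new generators.} The element $a:=s^{-1}t$ centralizes $mK$, and $\E(\lambda_G(a)^l)=0$ for $l\neq0$. So $\lambda_G(a)$ is a Haar unitary. Choose an injective Borel map $h\colon\T\to(0,2]$ that carries Haar measure to the quarter circle law, and put
\[
    b:=h(\lambda_G(a))\qquad\text{ and }\qquad c:=\lambda_G(s)b.
\]
Then $b$ is injective and generates the same von Neumann algebra as $\lambda_G(a)$. By polar decomposition, $c$ generates the same algebra as $\lambda_G(s)$ and $\lambda_G(t)$.

We work in $L(G)\otimes M_2(\C)$, with matrix units $f_{ij}$. Put $\cN:=L(S)\otimes M_2(\C)$, and let $\cD:=L(mK)\oplus L(nK)$ sit on the diagonal. Define $\mathcal F\colon\cN\to\cD$ by $\mathcal F((x_{ij})):=\E_{mK}(x_{11})\oplus\E_{nK}(x_{22})$, and put $\mathcal F_1:=\mathcal F\circ(\E\otimes\mathrm{id})$. Consider
\[
    y:=c\otimes f_{21}+c^*\otimes f_{12}\qquad\text{ and }\qquad\beta(d_1\oplus d_2):=\theta^{-1}(d_2)\oplus\theta(d_1).
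\]
Then $\beta$ is an automorphism of $\cD$ with $\beta^2=\mathrm{id}$, and $yd=\beta(d)y$ for $d\in\cD$. Odd powers of $y$ are off-diagonal, and $\mathcal F_1(y^{2k})$ is the Catalan number $C_k$. Hence the odd moments of $y$ vanish and
\[
    \mathcal F_1(d_0yd_1\cdots yd_{2k})=C_k\,d_0\beta(d_1)d_2\cdots\beta(d_{2k-1})d_{2k}.
\]
In any non-crossing pairing, the number of arcs above $d_j$ has the parity of $j$. Thus $y$ is semicircular over $\cD$ with covariance $\beta$.\\

\noindent\textbf{Step 2: $y$ is free from $\cN$ over $\cD$.} Put $\gamma_1:=e$ and $\gamma_2:=s$. Let $\cP$ be the von Neumann algebra spanned by the $\lambda_G(g)\otimes f_{ij}$ with $g\in\gamma_i(mK\times\langle a\rangle)\gamma_j^{-1}$. It contains $\cD$ and $y$. The kernel of $\mathcal F_1$ in $\cP$ is the $\sigma$-weakly closed left $\cD$-module generated by the elements
\begin{align}\label{eqn:P_letters}
    \lambda_G(w)\otimes f_{ij},\qquad w=\gamma_ia^l\gamma_j^{-1}\neq e,\quad l\in\Z.
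\end{align}
As a reduced word in $s$ and $t$, such a $w$ begins with exponent $-1$ if $i=1$ and with exponent $+1$ if $i=2$. It ends with exponent $+1$ if $j=1$ and with exponent $-1$ if $j=2$. The kernel of $\mathcal F$ in $\cN$ is a $\cD$-bimodule, and is the $\sigma$-weakly closed span of the elements
\begin{align}\label{eqn:N_letters}
    \lambda_G(g)\otimes f_{ij},\qquad g\in S,\quad\text{with }g\notin mK\text{ if }i=j=1,\quad\text{and }g\notin nK\text{ if }i=j=2.
\end{align}

Consider a non-zero alternating product of elements of the forms (\ref{eqn:P_letters}) and (\ref{eqn:N_letters}) that contains at least one of the former. Each interior factor $\lambda_G(g)\otimes f_{ij}$ of the form (\ref{eqn:N_letters}) sits between two stable letters. If $i\neq j$, these have the same exponent. If $i=j=1$, their exponents are $+1$ and $-1$, in that order, and $g\notin mK$. If $i=j=2$, their exponents are $-1$ and $+1$, and $g\notin nK$. The resulting word in $G$ is therefore reduced, and by Britton's lemma \cite[Chapter IV]{LS77} it does not represent an element of $S$. So $\mathcal F_1$ vanishes on the product. Freeness of $\cP$ and $\cN$ over $\cD$ follows by linearity and separate $\sigma$-weak continuity of multiplication.\\

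\noindent\textbf{Step 3: covariances.} By \ref{S:free}, $y$ is semicircular over $\cN$ with covariance $\beta\circ\mathcal F$. By \ref{S:entries}, $\{c,c^*\}$ is semicircular over $L(S)$. For $x\in L(S)$, evaluating the covariance at $x\otimes f_{ij}$ gives
\begin{align}\label{eqn:covariances}
    \E(c^*xc)=\theta^{-1}(\E_{nK}(x)),\qquad\E(cxc^*)=\theta(\E_{mK}(x)),\qquad\E(cxc)=\E(c^*xc^*)=0.
\end{align}
Let $(e_{ij})_{i,j\in I}$ be the matrix units from Lemma~\ref{lem:base}, and identify $e_{00}L(S)e_{00}$ with $Q$. The element $\E_{nK}(e_{ii})$ is $\frac1n$ times the spectral projection of $L(nK)$ for the character $i|_{nK}$. The map $\theta^{-1}$ sends this projection to the spectral projection of $L(mK)$ for $i\circ\theta$. Since $j|_{mK}=i\circ\theta$ exactly when $mj=ni$, we obtain
\[
    \theta^{-1}(\E_{nK}(e_{ii}))=\frac1n\sum_{j\colon mj=ni}e_{jj},\qquad\text{ and similarly }\qquad\theta(\E_{mK}(e_{jj}))=\frac1m\sum_{i\colon ni=mj}e_{ii}.
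\]
Put $c_{ij}:=e_{0i}ce_{j0}$. By (\ref{eqn:covariances}) and Lemma~\ref{lem:base}, $\E(c_{ij}^*c_{ij})=0$ unless $ni=mj$, so only these entries can be non-zero. When $ni=mj$, we get
\begin{align}\label{eqn:entries}
    \E(c_{ij}^*xc_{ij})=\frac1n\,\omega(x)\qquad\text{ and }\qquad\E(c_{ij}xc_{ij}^*)=\frac1m\,\omega(x)\qquad x\in Q.
\end{align}
All other covariances among the entries and their adjoints vanish.\\

\noindent\textbf{Step 4: the corner.} The group $G$ is the free product of the subgroups $\langle S,s_q,t_q\rangle$ amalgamated over $S$, so their von Neumann algebras are free over $L(S)$. By \ref{S:union} and \ref{S:entries}, the entries $c_{q,ij}$ for all $q$, together with their adjoints, form a semicircular family over $Q$. The only non-zero covariances are those in (\ref{eqn:entries}). By Step 1, this family and $Q$ generate $e_{00}L(G)e_{00}$.

Now apply \ref{S:free} with $\cD=\C$ and the faithful normal state $\omega\circ\E$ on $e_{00}L(G)e_{00}$. It shows that the family is free from $Q$ and is semicircular over $\C$. Its joint $*$-distribution is therefore that of the operators
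\[
    n_q^{-1/2}\ell(\xi_{q,ij})+m_q^{-1/2}\ell(\eta_{q,ij})^*\qquad q\in\Lambda\cap(0,1),\quad n_qi=m_qj,
\]
where all the vectors are orthonormal. Up to a scalar, the adjoint of such an operator is $\ell(\eta_{q,ij})+q^{1/2}\ell(\xi_{q,ij})^*$. Every $q$ occurs, since one can take $i=j=0$. By \ref{F:circular}, $e_{00}L(G)e_{00}$ is the free Araki--Woods factor of a direct sum of characters whose parameters generate $\Lambda$. By \ref{F:class} it is isomorphic to $T_\Lambda$. As $T_\Lambda$ is of type $\mathrm{III}$, we conclude that
\[
    L(G)\cong T_\Lambda\vt B(\ell^2(I))\cong T_\Lambda.\qedhere
\]
\end{proof}

\subsection{The classification}

\begin{thm}[{Theorem~\ref{introthm:C}}]\label{thm:FAW}
For a free Araki--Woods factor $M=\Gamma(\H_\R,U)''$ as above, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
    \item $M\cong L(G)$ for a totally disconnected locally compact group $G$;
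    \item $M\cong L(G)$ for a locally compact group $G$;
    \item $M$ is square integrable;
    \item the complexification of $U$ is a direct sum of characters $t\mapsto q^{it}$ with $q\in\Q_+$.
\end{enumerate}
\end{thm}
\begin{proof}
If $U$ is trivial, then $M$ is a free group factor and all four statements hold. So assume $U$ is non-trivial. The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are immediate.\\

\noindent\textbf{(iii)$\Rightarrow$(iv):} By \ref{F:tau}, $M$ is non-injective and $M\vt B(\ell^2)\cong M$. Hence $M$ is not fibered, by \ref{F:solid}. Theorem~\ref{thm:dichotomy} provides a rational weight on $M$. By \ref{F:tau} again, Lemma~\ref{lem:tau} applies to the complexification of $U$.\\

\noindent\textbf{(iv)$\Rightarrow$(i):} By \ref{F:class}, $M\cong T_\Lambda$ for a non-trivial subgroup $\Lambda\leq\Q_+$. Theorem~\ref{thm:realization} gives $M\cong L(G_\Lambda)$.
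\end{proof}

\end{document}
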